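# Matrix multiplication over F₂ and F₃ needs more than 3n² products

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $R_K(n)$ be the least number of product gates in a bilinear circuit that multiplies two $n\times n$ matrices over the field $K$. This is the rank of matrix multiplication. Let $L_K(n)\le R_K(n)$ be the corresponding number for quadratic circuits.

**Previous results.** Bshouty [4] proved a lower bound of $2.5n^2-o(n^2)$ over $\mathbb F_2$, and Bläser [2, 3] proved $2.5n^2-3n$ over every field. Shpilka [14] proved
$$R_{\mathbb F_2}(n)\ge L_{\mathbb F_2}(n)\ge 3n^2-O(n^{5/3}),\qquad R_{\mathbb F_p}(n)\ge\Big(2.5+\frac{1.5}{p^3-1}\Big)n^2-o(n^2).$$
Landsberg [9] proved $R_{\mathbb C}(n)\ge 3n^2-o(n^2)$ using the Koszul flattenings of Landsberg and Ottaviani [10]. Massarenti and Raviolo [12] improved his error term, and Derksen and Makam [7] studied these flattenings in arbitrary characteristic. To my knowledge, no leading constant above 3 has been proved over any field. Recent accounts [11, 15, 16] still quote the bounds of Shpilka and Landsberg.

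**New results.** We exceed the constant 3, in both of Shpilka's models.

**Theorem 1.**

- **(a)** $R_{\mathbb F_2}(n)\ge \frac{23+\sqrt{17}}8\,n^2-o(n^2)$. The constant is $3.3903\ldots$
- **(b)** $L_{\mathbb F_2}(n)\ge 3.02\,n^2$ for all large $n$.
- **(c)** $R_{\mathbb F_3}(n)\ge 3.12\,n^2$ for all large $n$.

We obtain no constant above 3 for other fields. However, parts (a) and (c) follow from a structure theorem that holds over every field. It says that the linear forms in a short circuit are nearly in general position.

**Theorem 2.** Fix $0\le\varepsilon<2/5$. Suppose that, over any field,
$$\operatorname{tr}(xyz)=\sum_{i=1}^m\mu_i(x)\eta_i(y)\gamma_i(z),\qquad m\le(3+\varepsilon)n^2 .$$
Then for every $S\subseteq[m]$, each of the families $(\mu_i)_{i\in S}$, $(\eta_i)_{i\in S}$, $(\gamma_i)_{i\in S}$ has rank at least
$$\min\{(1-\varepsilon^2)n^2,\ |S|-(\varepsilon+2\varepsilon^2)n^2\}-o(n^2).$$

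Over $\mathbb F_2$ this leads to a contradiction. A random low-rank matrix $y$ activates about half of the gates, and Sylvester's rank inequality forces the forms at those gates to be highly dependent.

The main step toward Theorem 2 is a lower bound for matrix multiplication restricted to an arbitrary subspace (Proposition 7). Its proof adds up the contributions of Koszul flattenings of different degrees.

**Borrowed tools.** We use the sparse substitution lemma and the coding viewpoint of [14] (see also [2, 4]), Koszul flattenings [10], Flanders' argument on spaces of bounded rank [8] (see [6] for a related use), Harder–Narasimhan filtrations, and the local LYM inequality. The use of the linear programming bound for codes in this subject goes back to Brown and Dobkin [5]. That bound is needed only for (c), and it is the only nonelementary result that we quote without proof.

## 2. Notation and four lemmas

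Put $N=n^2$, $M=M_n(K)$ and $V=M\oplus M$. All $o(\cdot)$ terms refer to $n\to\infty$ and are uniform in the circuit and in the sets and subspaces considered.

A quadratic circuit for the product $yz$, with $m$ product gates ("gates"), gives an identity
$$\operatorname{tr}(xyz)=\sum_{i=1}^m\mu_i(x)f_i(v)g_i(v),\qquad v=(y,z)\in V,$$
where $\mu_i,f_i,g_i$ are linear forms. The circuit is bilinear if $f_i=\eta_i(y)$ and $g_i=\gamma_i(z)$. In that case the three *factors* $x,y,z$ play cyclically symmetric roles.

Identify $v$ with the $2n\times n$ matrix $\binom{y}{z^T}$. Identify $V^*$ with $V$ by the entrywise inner product. Polarizing the identity in $v$ gives
$$\hat x v=\sum_{i=1}^m\mu_i(x)\big(f_i(v)\,g_i+g_i(v)\,f_i\big),\qquad \hat x=\begin{pmatrix}0&x^T\\x&0\end{pmatrix}.\tag{1}$$
For a subspace $X\subseteq M$, an *$X$-circuit* is an identity (1) that is required to hold only for $x\in X$. Since $x\mapsto\hat x$ is injective, its forms $\mu_i$ span $X^*$.

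The *support* of $x$ is $\{i:\mu_i(x)\ne0\}$. The support of $v$ is $\{i:(f_i(v),g_i(v))\neq0\}$. In a bilinear circuit, the supports of $y$ and $z$ are defined by $\eta$ and $\gamma$. The *weight* of an element is the size of its support, and the support of a subspace is the union of the supports of its elements.

We write $\operatorname{rk}\mu_S$ and $\ker\mu_S$ for the rank and the common kernel of $(\mu_i)_{i\in S}$. We also put
$$W(S)=\{v\in V: f_i(v)=g_i(v)=0\text{ for all }i\in S\}.$$
We use Sylvester's inequality in the form
$$\operatorname{rank}\sum_{i\in S}a_i\otimes b_i\ \ge\ \operatorname{rk}a_S+\operatorname{rk}b_S-|S|.$$

For $X\subseteq M$, let $\ker X$ be the common kernel of its elements, and let $XU$ be the span of all $xu$ with $x\in X$, $u\in U$. Put
$$d(X)=\frac{\dim X}{N},\qquad l(X)=\frac{\dim XK^n}{n},\qquad r(X)=\frac{\operatorname{codim}\ker X}{n},\qquad w(X)=l(X)+r(X).$$
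Then $d(X)\le l(X)r(X)$. Also, with $\hat X=\{\hat x:x\in X\}$,
$$n\,w(X)=\operatorname{codim}\ker\hat X=\dim \hat XK^{2n}.$$

The minimizers of a submodular function on subspaces are closed under sums, so there is a unique largest minimizer. We use this several times.

**Lemma 3 (sparse substitution [14]).** Let $(\mu_i)_{i\in I}$ be independent linear forms on $X$. Let $Q$ be a polynomial of degree at most $D$ on $X^k$ that is not the zero function. Then there is $\mathbf x=(x_1,\dots,x_k)$ with $Q(\mathbf x)\neq0$ such that all but at most $D$ of the $\mu_i$ vanish on every $x_j$.

*Proof.* Extend the $\mu_i$ to a coordinate system. If $K$ is finite, reduce all exponents of $Q$ below $|K|$. Choose a monomial of $Q$ and set all variables outside it to zero. The result is a nonzero function of at most $D$ variables. ∎

Extending the field preserves circuits and the ranks of families of forms. **From here to the end of Section 4 we assume that $K$ is algebraically closed.**

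**Lemma 4.** Let $\mathcal L\subseteq\operatorname{Hom}(E,E')$ be a linear space whose maximum rank is $\rho$. There are a subspace $\mathcal L'\subseteq\mathcal L$ of codimension at most $\rho$ and a subspace $U\subseteq E$ with
$$\operatorname{codim}U+\dim\mathcal L'U\le \rho.$$

*Proof.* If $A\in\mathcal L$ has rank $\rho$, then $\mathcal L\ker A\subseteq\operatorname{im}A$. This is Flanders' observation: put $A$ in normal form, and examine the coefficient of $t$ in the $(\rho+1)$-minors of $A+tB$ for $B\in\mathcal L$.

We induct on $\rho$. Fix $A$ of rank $\rho$. If $\mathcal L\ker A=0$, take $U=\ker A$ and $\mathcal L'=\mathcal L$.

Otherwise choose $u\in\ker A$ such that $Z=\mathcal Lu$ has dimension $s>0$. The space $\mathcal L_1=\{B\in\mathcal L:Bu=0\}$ has codimension $s$ and contains $A$. Its elements of rank $\rho$ are therefore dense in it. By Flanders' observation, the image of each of them contains $Z$. Hence the image of $\mathcal L_1$ in $\operatorname{Hom}(E,E'/Z)$ has maximum rank $\rho-s$.

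Apply induction to this image and take the preimage in $\mathcal L_1$. Both the codimension and $\dim \mathcal L'U$ increase by at most $s$. ∎

Fix $k$. Write $\Lambda^p=\Lambda^pK^k$, and let $e_1,\dots,e_k$ be the standard basis of $K^k$. For $0\le p<k$ and $\mathbf x\in\operatorname{Hom}(E,E')^k$, the Koszul flattening is
$$\Phi_p(\mathbf x):\Lambda^p\otimes E\to\Lambda^{p+1}\otimes E',\qquad \omega\otimes u\mapsto\sum_j(e_j\wedge\omega)\otimes x_ju .$$
For a subspace $X\subseteq\operatorname{Hom}(E,E')$, define
$$\kappa_p(X)=\max_{\mathbf x\in X^k}\operatorname{rank}\Phi_p(\mathbf x),\qquad 
c_p(X)=\min_{U\subseteq E}\Big[\tbinom kp\operatorname{codim}U+\tbinom k{p+1}\dim XU\Big].$$
Put $\theta_p=\binom k{p+1}/\binom kp=(k-p)/(p+1)$. This decreases with $p$.

**Lemma 5.** There is $X'\subseteq X$ of codimension at most $k\kappa_p(X)$ with $c_p(X')\le\kappa_p(X)$.

*Proof.* Apply Lemma 4 to $\Phi_p(X^k)$. The preimage of $\mathcal L'$ in $X^k$ contains $(X')^k$ for some $X'$ of codimension at most $k\kappa_p(X)$.

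Put $\mathcal L''=\Phi_p((X')^k)$. The submodular function $\mathcal U\mapsto\operatorname{codim}\mathcal U+\dim\mathcal L''\mathcal U$, defined on subspaces of $\Lambda^p\otimes E$, has minimum at most $\kappa_p(X)$. It is $GL_k$-invariant, so its largest minimizer $\mathcal U$ is $GL_k$-invariant.

Invariance under diagonal matrices gives $\mathcal U=\bigoplus_{|I|=p}e_I\otimes U_I$. Invariance under permutations shows that all $U_I$ equal a single space $U$. Then $\mathcal L''\mathcal U=\Lambda^{p+1}\otimes X'U$, which proves the claim. ∎

**Lemma 6.** Let $(t_h)_{h\in\mathcal G}$ be finitely many nonzero vectors of $K^k$. For $0\le p<k$, let $D_p\subseteq\bigoplus_h t_h\wedge\Lambda^p$ be subspaces with $D_p\wedge K^k\subseteq D_{p+1}$ for $p<k-1$. Then $\dim D_p/\binom{k-1}p$ is nondecreasing in $p$ and is at most $|\mathcal G|$.

*Proof.* Choose a hyperplane $H\subset K^k$ containing no $t_h$. The maps $\omega\mapsto t_h\wedge\omega$ identify $\bigoplus_h\Lambda^pH$ with $\bigoplus_ht_h\wedge\Lambda^p$, compatibly with right multiplication by $H$. This gives the upper bound.

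Fix a basis of $H$. Order the monomials $(h,I)$, where $I\subseteq[k-1]$, first by $h$ and then by $\sum_{j\in I}2^j$. If $(h,I)$ is the leading monomial of an element of $D_p$ and $j\notin I$, then $(h,I\cup\{j\})$ is the leading monomial of an element of $D_{p+1}$. Double counting gives $(k-1-p)\dim D_p\le(p+1)\dim D_{p+1}$. ∎

## 3. The cost of a subspace

**Proposition 7.** Let $0<\delta<1$ and $n\ge n_0(\delta)$. Every subspace $X\subseteq M$ has a subspace $X_1$ with $d(X_1)\ge d(X)-\delta$ such that every $X_1$-circuit has at least
$$\big(d(X_1)+w(X_1)-\delta\big)N$$
gates.

*Proof.* Put $\tau=\delta/2$. Fix an integer $s\ge30/(\tau\delta)$, and put $k=s^2$ and $P=k-s$. Constants in $O(\cdot)$ may depend on $\delta$.

*Step 1: choosing subspaces.* Let $X_1\subseteq X$ maximize $d(X_1)-\tau w(X_1)$. Then $d(X_1)\ge d(X)-\delta$, and
$$w(X')\ge w(X_1)-\frac{d(X_1)-d(X')}{\tau}\qquad\text{for all }X'\subseteq X_1.\tag{2}$$

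Next let $X_2\subseteq X_1$ maximize $\dim X_2-\sqrt n\sum_{p<k}c_p(\hat X_2)$. It has codimension $O(n^{3/2})$ in $X_1$. No $c_p$ increases on passing to a subspace. So comparing $X_2$ with the subspace supplied by Lemma 5 gives
$$\kappa_p(\hat X_2)\ge c_p(\hat X_2)-O(\sqrt n)\qquad(0\le p<k).\tag{3}$$

*Step 2: removing gates.* Consider an $X_1$-circuit with $m$ gates. For each $p$, choose a minor of $\Phi_p$ of size $\kappa_p(\hat X_2)$ that is not identically zero on $\hat X_2^k$. The product of these minors has degree $O(n)$.

By Lemma 3, there is $\mathbf x\in X_2^k$ such that $\hat{\mathbf x}=(\hat x_1,\dots,\hat x_k)$ attains every $\kappa_p(\hat X_2)$ and such that at least $\dim X_2-O(n)$ of the $\mu_i$ vanish on all the $x_j$. Let $G$ be the set of gates with $(\mu_i(x_j))_j\ne0$. Then
$$m\ge |G|+\dim X_1-O(n^{3/2}).\tag{4}$$
Split each gate of $G$ into its two terms in (1). This gives
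$$\hat x_jv=\sum_{h\in\mathcal G}t_{h,j}\,a_h(v)\,b_h,\qquad |\mathcal G|=2|G|,\quad 0\neq t_h\in K^k,\quad a_h\in V^*,\quad b_h\in V.$$

*Step 3: a filtration.* Let $E=K^{2n}$. Let $U_p\subseteq E$ be the largest minimizer of
$$\varphi_p(U)=\theta_p\dim\hat X_2U-\dim U.$$
It attains the minimum that defines $c_p(\hat X_2)$. Put $Z_p=\hat X_2U_p$, $u_p=\dim U_p$ and $z_p=\dim Z_p$.

These spaces are nested. Indeed, submodularity and $\theta_{p+1}<\theta_p$ give
$$\begin{aligned}\varphi_{p+1}(U_p+U_{p+1})-\varphi_{p+1}(U_{p+1})&\le\varphi_{p+1}(U_p)-\varphi_{p+1}(U_p\cap U_{p+1})\\&\le\varphi_p(U_p)-\varphi_p(U_p\cap U_{p+1})\le0,\end{aligned}$$
so $U_p\subseteq U_{p+1}$.

The optimality of $U_{p+1}$ gives $\theta_{p+1}(z_{p+1}-z_p)\le u_{p+1}-u_p$. Hence, for $p<P$,
$$\frac k{k-p}(u_{p+1}-u_p)\ge\frac k{k-p}\cdot\frac{k-p-1}{k+1}\,\Delta_p\ge\Big(1-\frac2s\Big)\Delta_p,\tag{5}$$
where $\Delta_p=(u_{p+1}+z_{p+1})-(u_p+z_p)$.

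The flattening $\Phi_p(\hat{\mathbf x})$ induces a map
$$\bar\Phi_p:\Lambda^p\otimes E/U_p\to\Lambda^{p+1}\otimes E/Z_p,$$
and $\operatorname{rank}\Phi_p(\hat{\mathbf x})\le\binom k{p+1}z_p+\operatorname{rank}\bar\Phi_p$. By (3), the kernel of $\bar\Phi_p$ has dimension $O(\sqrt n)$.

*Step 4: adding up the degrees.* For $U\subseteq E$, let $U^n\subseteq V$ be the space of matrices whose columns lie in $U$. Let $D_p(U)$ be the image of $\Lambda^p\otimes U^n$ under
$$\omega\otimes v\mapsto\big(a_h(v)\,t_h\wedge\omega\big)_{h\in\mathcal G}.$$
Put $\phi_p(U)=\dim D_p(U)/\binom{k-1}p$. By Lemma 6, for $p<k-1$,
$$\phi_p(U)\le\phi_{p+1}(U)\le2|G|.$$

Composing the displayed map with $(\omega_h)_h\mapsto\sum_h\omega_h\otimes b_h$ gives $\Phi_p(\hat{\mathbf x})$, applied to each of the $n$ columns. Reduce the result modulo $\Lambda^{p+1}\otimes Z_p^n$. Then $D_p(U_p)$ maps to zero, while $D_p(U_{p+1})$ maps onto $n$ copies of $\bar\Phi_p(\Lambda^p\otimes U_{p+1}/U_p)$. Therefore, for $p<P$,
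$$\phi_{p+1}(U_{p+1})\ge\phi_p(U_{p+1})\ge\phi_p(U_p)+\frac{k}{k-p}\,n\,(u_{p+1}-u_p)-O(n^{3/2}).$$
Summing over $p<P$ and using (5), we obtain
$$2|G|\ge\Big(1-\frac2s\Big)n\,(u_P-u_0+z_P-z_0)-O(n^{3/2}).\tag{6}$$

*Step 5: the ends of the filtration.* Comparing $U_0$ with $0$ gives $z_0\le2n/k$. Comparing $U_P$ with $E$ gives $2n-u_P\le2n\theta_P\le4n/s$. Consequently, both of the subspaces
$$\{x\in X_2:\hat xU_0=0\},\qquad\{x\in X_2:\hat xE\subseteq Z_P\}$$
have codimension at most $8N/s$ in $X_2$. Their values of $w$ are at most $(2n-u_0)/n$ and $z_P/n$, respectively. By (2),
$$\min(2n-u_0,\ z_P)\ge\Big(w(X_1)-\frac 8{\tau s}-o(1)\Big)n.$$
Substituting in (6) gives
$$2|G|\ge\Big(2w(X_1)-\frac{30}{\tau s}-o(1)\Big)N.$$
Together with (4) and the choice of $s$, this proves the proposition. ∎

Take $X=M$ and use $w\ge2\sqrt d$. This recovers Landsberg's constant, for quadratic circuits and in every characteristic.

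**Corollary 8.** Over every field, $L_K(n)\ge3n^2-o(n^2)$.

### Solid subspaces

Fix a circuit with $m\le4N$ gates and a number $0<\lambda<1$. The function
$$\psi(X)=\dim X-\lambda|\operatorname{supp}X|$$
is supermodular. Call $X$ *solid* if $\psi(X')\le\psi(X)$ for all $X'\subseteq X$.

For any subspace $Y$, let $Y^\circ$ be the largest maximizer of $\psi$ among the subspaces of $Y$. It is solid, and
$$d(Y^\circ)\ge d(Y)-4\lambda.$$
It contains every solid $X\subseteq Y$, because $\psi(X+Y^\circ)\ge\psi(Y^\circ)+\psi(X)-\psi(X\cap Y^\circ)\ge\psi(Y^\circ)$.

**Proposition 9.** Let $n\ge n_0(\lambda)$. If $X\subseteq M$ is solid with support $F$, then
$$|F|\ge\dim X+2N-\dim W(F)-\lambda N.$$

*Proof.* Take $X_1$ from Proposition 7 with $\delta=\lambda^2/4$, and let $F_1$ be its support. Solidity gives $|F\setminus F_1|\le\delta N/\lambda$. Hence $\dim W(F_1)\le\dim W(F)+2\delta N/\lambda$.

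Let $V_0=\{v:\hat X_1v=0\}$, which has dimension $(2-w(X_1))N$. Choose a maximal family of forms that is independent on $V_0$, taking at most one of $f_i,g_i$ from each gate in $F_1$. After renaming, this family is $(f_i)_{i\in G}$ for some $G\subseteq F_1$.

We claim that $V_0\cap\ker f_G\subseteq W(F_1)$. Let $v\in V_0\cap\ker f_G$. By maximality, $f_i(v)=g_i(v)=0$ for $i\in F_1\setminus G$. Since $K$ is infinite, some $x_0\in X_1$ has support $F_1$. By (1),
$$0=\hat x_0v=\sum_{i\in G}\mu_i(x_0)g_i(v)f_i .$$
Independence gives $g_i(v)=0$ for $i\in G$, proving the claim. It follows that
$$|G|\ge(2-w(X_1))N-\dim W(F_1).$$

Since $f_G$ is independent on $V_0$, there is a linear map $\pi:V\to\ker f_G$ with $v-\pi v\in V_0$ for all $v$. For $x\in X_1$, the symmetric bilinear form $\langle v',\hat xv\rangle$ is unchanged when $\pi$ is applied to both arguments. So replacing $f_i,g_i$ by $f_i\pi,g_i\pi$ gives an $X_1$-circuit that uses only the gates in $F_1\setminus G$. By Proposition 7,
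$$|F_1|-|G|\ge\dim X_1+w(X_1)N-\delta N.$$
Add the last two displays and use $2\delta+2\delta/\lambda\le\lambda$. ∎

## 4. Proof of Theorem 2

Choose $\lambda>0$ so small that $e:=\varepsilon+18\lambda\le2/5$, and let $n$ be large. We consider solid subspaces of all three factors, which are ordered cyclically as $x\to y\to z\to x$.

For a solid $X$, let $X^+$ be the largest solid subspace of the next factor whose support is disjoint from that of $X$. Define $X^-$ in the same way in the previous factor.

In a bilinear circuit, $W(F)=\ker\eta_F\oplus\ker\gamma_F$. So Proposition 9 and cyclic symmetry give, for every solid $X$,
$$|\operatorname{supp}X|/N\ge d(X)+2-d(X^+)-d(X^-)-9\lambda.\tag{7}$$

If $x$ and $y$ have disjoint supports, then $\operatorname{tr}(xyz)=0$ for all $z$, so $xy=0$. Hence
$$r(X)+l(X^+)\le1,\qquad r(X^-)+l(X)\le1.\tag{8}$$

Call a pair $(X,Y)$ *closed* if $Y=X^+$ and $X=Y^-$. Adding (7) for the two members of a closed pair, whose supports are disjoint, gives
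$$d(X^-)+d(Y^+)\ge1-e.\tag{9}$$

The operations $+$ and $-$ reverse inclusions, and $X\subseteq X^{+-}$ and $X\subseteq X^{-+}$. It follows that $(X^{+-},X^+)$ and $(X^-,X^{-+})$ are closed pairs. Applying (9) to them gives, for every solid $X$,
$$d(X^-)+d(X^{++})\ge1-e,\qquad d(X^+)+d(X^{--})\ge1-e.\tag{10}$$

By (8) and (10), $r(X^+)\le1-d(X^{++})\le e+d(X^-)$. Likewise $l(X^-)\le e+d(X^+)$. Using $d\le lr$ and (8), we get
$$d(X^+)\le(1-r(X))\big(e+d(X^-)\big),\qquad d(X^-)\le(1-l(X))\big(e+d(X^+)\big).\tag{11}$$

Let $\sigma$ be the maximum of $\min(d(X),d(Y))$ over all pairs of solid subspaces that lie in different factors and have disjoint supports. The maximum is attained by a closed pair $(X,Y)$. We show that $\sigma\le e^2$.

**Step 1: $\sigma<0.3$.** Suppose that $a=d(X)$ and $b=d(Y)$ are both at least $0.3$. We have $l(X)\ge a/r(X)$ and $r(Y)\ge b/l(Y)$. Inequalities (9) and (11), with $e\le0.4$, give
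$$0.6\le(0.4+b)\Big(1-\frac a{r(X)}\Big)+(0.4+a)\Big(1-\frac b{l(Y)}\Big).$$
Since $r(X)+l(Y)\le1$, Cauchy–Schwarz bounds the right side by
$$0.8+a+b-\Big(\sqrt{a(0.4+b)}+\sqrt{b(0.4+a)}\Big)^2\le0.8+0.6(a+b)-4ab-0.8\sqrt{ab}.$$
Here we used $\sqrt{(0.4+a)(0.4+b)}\ge0.4+\sqrt{ab}$.

From $(a-0.3)(b-0.3)\ge0$ we get $0.6(a+b)\le2ab+0.18$. Thus
$$0.6\le0.98-2ab-0.8\sqrt{ab}\le0.56,$$
a contradiction.

**Step 2: $\sigma\le e^2$.** By (9) and Step 1, one of $d(X^-)$ and $d(Y^+)$ exceeds $\sigma$. The two cases are mirror images, so assume $d(X^-)>\sigma$.

The definition of $\sigma$ forces $d(X)=\sigma$ and $d(X^{--})\le\sigma$. By (10), $d(X^+)\ge1-e-\sigma>\sigma$. So both $X^+$ and $X^-$ have $d>\sigma$. Therefore all four of $X^{++},X^{+-},X^{-+},X^{--}$ have $d\le\sigma$.

Put $u_+=d(X^{++})$, $u_-=d(X^{--})$ and $t=e+\sigma$. Applying (11) to $X^+$ and to $X^-$ gives
$$r(X^+)\le1-u_+/t,\qquad l(X^-)\le1-u_-/t.$$
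By (8) and (10),
$$1-e-u_-\le d(X^+)\le(1-r(X))(1-u_+/t),$$
$$1-e-u_+\le d(X^-)\le(1-l(X))(1-u_-/t).$$
Let $\chi(u)=(1-e-u)/(1-u/t)$. Multiplying the two inequalities and using $l(X)r(X)\ge\sigma$, we obtain
$$\chi(u_+)\chi(u_-)\le(1-l(X))(1-r(X))\le(1-\sqrt\sigma)^2.$$
The function $\chi$ is positive and monotone on $[0,\sigma]$. So at least one of
$$\chi(0)=1-e,\qquad\chi(\sigma)=t(1-t)/e$$
is at most $1-\sqrt\sigma$.

Suppose that $\sigma>e^2$. Then $\chi(0)>1-\sqrt\sigma$, so
$$t(1-t)\le e(1-\sqrt\sigma)<e(1-e).$$
Since $t>e$, this forces $t>1-e\ge0.6$, and hence $\sigma>0.2$. As $0.6<t\le0.4+\sigma$, we conclude that
$$(0.4+\sigma)(0.6-\sigma)\le t(1-t)\le0.4(1-\sqrt\sigma).$$

- For $0.2<\sigma\le0.25$, the left side is at least $0.2275$ and the right side is below $0.222$.
- For $0.25\le\sigma<0.3$, the left side is at least $0.21$ and the right side is at most $0.2$.

Both cases are impossible, so $\sigma\le e^2$.

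**Conclusion.** Given $S$, now let $X=(\ker\mu_S)^\circ$. Then $d(X)\ge1-\operatorname{rk}\mu_S/N-4\lambda$.

If $d(X)\le e^2$, then $\operatorname{rk}\mu_S\ge(1-e^2-4\lambda)N$.

Otherwise $d(X^+),d(X^-)\le e^2$. Since $|\operatorname{supp}X|\le m-|S|$, inequality (7) gives
$$\operatorname{rk}\mu_S\ge|S|-(\varepsilon+2e^2+13\lambda)N.$$

As $\lambda$ is arbitrarily small, the theorem follows for $\mu$. It follows for $\eta$ and $\gamma$ by symmetry. ∎

**Corollary 10 (forbidden weights).** In the setting of Theorem 2, let $y$ have rank at most $\rho n$ and weight $sN$. Then
$$s\le2\varepsilon+4\varepsilon^2+\rho+o(1)\qquad\text{or}\qquad s\ge2-2\varepsilon^2-\rho-o(1).$$

*Proof.* Let $S=\operatorname{supp}y$. The bilinear form $(x,z)\mapsto\operatorname{tr}(xyz)$ has rank $n\operatorname{rank}y$, and it equals $\sum_{i\in S}\eta_i(y)\,\mu_i\otimes\gamma_i$. Sylvester's inequality gives $\operatorname{rk}\mu_S+\operatorname{rk}\gamma_S\le(s+\rho)N$. Now apply Theorem 2. ∎

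## 5. Bilinear circuits over F₂ and F₃

### Proof of Theorem 1(a)

Write $R=R_{\mathbb F_2}$, and fix $0<\varepsilon<(\sqrt{17}-1)/8$. Suppose that $\liminf R(n)/n^2<3+\varepsilon$.

Then the sequence $R(n)-(3+\varepsilon)n^2$ is unbounded below. So for infinitely many $n$ it is negative and smaller than its previous term. For these $n$,
$$m:=R(n)<(3+\varepsilon)N,\qquad R(n)-R(n-1)<7n.$$

Take an optimal circuit for such an $n$. No $\eta_i$ is zero. We claim that no form occurs $7n$ or more times among the $\eta_i$.

Suppose that a form $\eta$ occurs $j$ times and involves the variable $y_{ab}$. Set column $a$ of $x$ to zero, so that $xy$ no longer depends on row $a$ of $y$. Replace $y_{ab}$ by the linear form in the other variables that makes $\eta$ vanish. This removes $j$ gates, and the remaining circuit still multiplies an $n\times(n-1)$ matrix by an $(n-1)\times n$ matrix. Hence $j\le R(n)-R(n-1)<7n$.

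Let $y$ be a sum of $q=\lceil\sqrt n\rceil$ matrices $uv^T$, where all the vectors are independent and uniform in $\mathbb F_2^n$. A nonzero form $\eta$ whose coefficient matrix has rank $j$ satisfies $\mathbb E(-1)^{\eta(y)}=2^{-jq}\le2^{-q}$. Therefore
$$\mathbb E\Big(\sum_i(-1)^{\eta_i(y)}\Big)^2\le7nm+2^{-q}m^2=o(N^2).$$
So some $y$ of rank $o(n)$ has weight $m/2+o(N)$. By Corollary 8, its weight $sN$ satisfies
$$\tfrac32-o(1)\le s\le\tfrac{3+\varepsilon}2+o(1).$$

On the other hand, $2\varepsilon+4\varepsilon^2<1.44$. Also $(3+\varepsilon)/2<2-2\varepsilon^2$, because $4\varepsilon^2+\varepsilon<1$. This contradicts Corollary 10.

Letting $\varepsilon$ tend to $(\sqrt{17}-1)/8$ proves (a). ∎

### Proof of Theorem 1(c)

We use the first linear programming bound, due to McEliece, Rodemich, Rumsey and Welch [13] for binary codes; see [1] for general alphabets. It states that ternary codes of growing length and relative distance at least $\Delta\in(0,2/3)$ have asymptotic rate at most
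$$H_3\Big(\frac{2-\Delta-2\sqrt{2\Delta(1-\Delta)}}3\Big),$$
where $H_3(t)=t\log_32-t\log_3t-(1-t)\log_3(1-t)$.

For $\Delta=0.5676$, the argument of $H_3$ is below $0.0104$. Since $H_3(t)\le t\,(1+\ln(2/t))/\ln3$, the rate is then below $0.0593$.

Suppose that bilinear circuits over $\mathbb F_3$ with $m\le3.12N$ exist for infinitely many $n$. Let $J$ be the space of matrices $y$ that vanish outside their first $\lceil n/5\rceil$ rows. Apply Corollary 10 with $\varepsilon=0.12$. For large $n$, every $y\in J$ is either *light*, with weight below $N/2$, or has weight at least $(1.7712-o(1))N$.

A sum of two light elements has weight below $N$, so it is light. Thus the light elements form a subspace $J_0$. The average weight in $J_0$ is $\frac23|\operatorname{supp}J_0|$, so $|\operatorname{supp}J_0|\le3N/4$.

By Corollary 8, the complement $S$ of this support has size at least $(2.25-o(1))N$. Theorem 2 gives $\operatorname{rk}\eta_S\ge(1-0.0144-o(1))N$. Hence $\dim J_0\le(0.0144+o(1))N$.

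Encode a complement of $J_0$ in $J$ by $y\mapsto(\eta_i(y))_i$, and pad with zeros to length $\lfloor3.12N\rfloor$. For large $n$, this code has
$$\text{rate}\ge\frac{0.1856}{3.12}-o(1)>0.0594,\qquad\text{relative distance}\ge\frac{1.7712}{3.12}-o(1)>0.5676.$$
This contradicts the linear programming bound. ∎

## 6. Quadratic circuits over F₂

A quadratic circuit has no cyclic symmetry, so we need a substitute for Theorem 2. In this section we consider circuits with $m\le3.02N$. In the proofs of the next two lemmas, we extend scalars to the algebraic closure.

**Lemma 11.** Let $W\subseteq V$ be a subspace, and let $q_i\in\{0,1,2\}$ be the rank of $(f_i,g_i)$ on $W$. Let $0\le\sigma\le1$. Suppose that for all $(y,z)\in W$, the columns of $y$ lie in $U_1$ and the columns of $z^T$ lie in $U_2$, where $\dim U_1,\dim U_2\le\sigma n$. If $(\mu_i)_{i\in I}$ is independent, then
$$\dim W\le\frac\sigma{1+\sigma}\sum_{i\notin I}q_i+o(N).$$

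*Proof.* Fix $k$, and let $p<k$ be the largest index with $\theta_p\ge\sigma$. Then
$$\frac{k-p}k\le\frac\sigma{1+\sigma}+\frac2k.$$

Let $\dim U\le\sigma n$, and apply Lemma 5 to $X=\operatorname{Hom}(U,K^n)$. We obtain $X'$ of codimension $O(n)$ and $U'\subseteq U$ such that
$$\kappa_p(X)\ge\tbinom kp(\dim U-\dim U')+\tbinom k{p+1}\dim X'U'.$$
The codimension of $X'$ is at least $\dim U'\cdot(n-\dim X'U')$, so one of these two factors is $O(\sqrt n)$. Since $\theta_p\ge\sigma$, either case gives $\kappa_p(X)\ge\binom kp\dim U-O(\sqrt n)$.

Apply Lemma 3 to a product of two minors. This gives $\mathbf x\in M^k$ with the following properties:

- Both $\Phi_p(\mathbf x|_{U_1})$ and $\Phi_p(\mathbf x^T|_{U_2})$ have kernels of dimension $O(\sqrt n)$.
- All but $O(n)$ of the $\mu_i$ with $i\in I$ vanish on every $x_j$.

Thus $\Phi_p(\hat{\mathbf x})$, applied column by column to $\Lambda^p\otimes W$, has rank at least $\binom kp\dim W-O(n^{3/2})$.

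By (1), this map is a sum of one term for each gate. The term of gate $i$ has rank at most $\binom{k-1}pq_i$, and it is zero if $\mu_i$ vanishes on every $x_j$. Hence
$$\dim W\le\frac{k-p}k\sum_{i\notin I}q_i+O(n^{3/2}).$$
Since $\sum_i q_i\le8N$ and $k$ is arbitrary, the lemma follows. ∎

Put
$$\nu(S)=\frac{|S|-\operatorname{rk}\mu_S}{N},\qquad h(s)=\tfrac12\Big(s-1+\sqrt{(s-1)^2+0.16}\Big).$$
The function $h$ is increasing and convex.

**Lemma 12.** Every set $S$ of gates satisfies $\nu(S)\le h(|S|/N)+o(1)$.

*Proof.* Fix $\lambda>0$. Let $X=(\ker\mu_S)^\circ$, let $F=\operatorname{supp}X$, and let $H=[m]\setminus F\supseteq S$. The maximality of $\psi(X)$ gives $X=\ker\mu_H$. So $d(X)=1-\rho$, where $\rho=\operatorname{rk}\mu_H/N$.

Since $|F|/N\le3.02-\rho-\nu(H)$, Proposition 9 gives
$$\dim W(F)/N\ge\nu(H)-0.02-\lambda.$$

By (1), $\hat XW(F)=0$. The spaces $\ker X$ and $\ker X^T$ have dimension at most $\rho n$, because $l(X),r(X)\ge d(X)$. Apply Lemma 11 to $W(F)$ with $\sigma=\rho$, taking $I\subseteq H$ to index a basis of the span of $\mu_H$. We get
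$$\nu(H)-0.02-\lambda\le\frac{2\rho}{1+\rho}\,\nu(H)+o(1).$$
Hence $(1-\rho)\nu(H)\le0.04+2\lambda+o(1)$.

Now $\nu(S)\le\nu(H)$ and $1-\operatorname{rk}\mu_S/N\le1-\rho+4\lambda$. Writing $s=|S|/N$, we obtain
$$\nu(S)\big(1-s+\nu(S)\big)\le0.04+O(\lambda)+o(1).$$
Solve this quadratic inequality and let $\lambda\to0$. ∎

### Proof of Theorem 1(b)

Suppose that quadratic circuits over $\mathbb F_2$ with $m\le3.02N$ exist for arbitrarily large $n$.

**Step 1: a large space of low-rank inputs.** Let $b=\lceil0.96n\rceil$. We first follow Shpilka's argument [14] to find a matrix $x$ of rank $b$ and small weight.

Put $k=\lfloor n^{1/3}\rfloor$. Consider $k$-tuples of matrices that vanish outside their first $b$ rows. The product of the leading $b\times b$ minors of all the differences $x_j-x_{j'}$, for $j<j'$, has degree at most $k^2n=o(N)$. It is not the zero function, because $\mathbb F_{2^b}$ embeds in $M_b(\mathbb F_2)$.

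Lemma 3 gives a tuple whose differences all have rank $b$ and on which at least $bn-o(N)$ of the $\mu_i$ vanish. Any other $\mu_i$ is nonzero on at most $k^2/4$ of the $\binom k2$ differences. So some difference $x$ has a support $S$ with
$$|S|\le(m-bn)/2+o(N).$$

Let $W=W(S)$. The map $v\mapsto\hat xv$ has rank $2bn$, and by (1) it is a sum of $2|S|$ terms of rank at most one. Thus $|S|\ge bn$. Sylvester's inequality gives $2bn\ge2(2N-\dim W)-2|S|$. Therefore
$$\dim W\ge(0.01-o(1))N,\qquad|\operatorname{supp}W|\le2.06N.\tag{12}$$
Moreover $\hat xW=0$. So $W$ satisfies the hypothesis of Lemma 11 with $U_1=\ker x$, $U_2=\ker x^T$ and $\sigma=0.04$.

**Step 2: a gap in the weights.** Let $v=(y,z)\in W$ have support $T$, and put $s=|T|/N$. For $i\in T$, let $\xi_i=f_i(v)g_i+g_i(v)f_i$.

The map $x'\mapsto\hat x'v=\sum_{i\in T}\mu_i(x')\xi_i$ has rank at most $n(\operatorname{rank}y+\operatorname{rank}z)\le0.08N$. By Sylvester's inequality,
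$$\dim\ker\xi_T\ge(2-\nu(T)-0.08)N.$$

On $\ker\xi_T$, the pair $(f_i,g_i)$ has rank at most 1 for every $i\in T$. Let $I$ index a basis of $M^*$ among the $\mu_i$ that extends a basis of the span of $\mu_{T^c}$. For the space $\ker\xi_T$ we then have
$$\sum_{i\notin I}q_i\le(m-N)+\nu(T^c)N.$$
Lemma 11 with $\sigma=1$ gives
$$2-\nu(T)-0.08\le\tfrac12\big(2.02+\nu(T^c)\big)+o(1).$$
By Lemma 12,
$$h(s)+\tfrac12h(3.02-s)\ge0.91-o(1).$$

The left side is convex in $s$. It is below $0.883$ at $s=0.4$ and below $0.892$ at $s=1.56$. So for large $n$, every $v\in W$ is either *light*, with weight below $0.4N$, or has weight above $1.56N$.

**Step 3: the contradiction.** By the gap, the light elements form a subspace $W_0\subseteq W$.

A uniformly random element of $W$ has a given gate in its support with probability at most $3/4$. By (12), the average weight in $W$ is at most $1.545N$. Hence at least a fraction $1-1.545/1.56>2^{-7}$ of $W$ is light. It follows that
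$$\dim W_0\ge(0.01-o(1))N.$$

Let $H=\operatorname{supp}W_0$. The average weight in $W_0$ is at least $|H|/2$, so $|H|\le0.8N$. Lemma 12 gives $\nu(H)\le h(0.8)+o(1)$, and $h(0.8)<0.124$.

Apply Lemma 11 to $W_0$ with $\sigma=0.04$, taking $I\subseteq H$ to index a basis of the span of $\mu_H$. This yields
$$\dim W_0\le\tfrac1{26}\cdot2\nu(H)N+o(N)<0.0096N$$
for large $n$, a contradiction. ∎
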